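\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\P}{{\mathbb P}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\Fil}{{\rm Fil}}
\newcommand{\Con}{{\rm Con}}
\newcommand{\Sp}{{\rm Sp}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{subsection}

\begin{document}

\title{Counting the exceptions to the ordinary reduction conjecture}
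\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of possible exceptions to Serre's conjecture on
ordinary primes, uniformly over all number fields of bounded degree.
We show the following: a) of the principally polarized abelian
threefolds of Faltings height at most $h$, whose number grows
exponentially in $h$, all but $h^c$ have ordinary reduction at a set of
primes of positive upper density; b) in every dimension, all but
$(h/\epsilon)^c$ of those with maximal Hodge group are ordinary at every
place above $p$, whatever its residue degree, for a set of rational
primes $p$ of upper density at least $1-\epsilon$; c) the analogue of b)
holds for smooth hypersurfaces, with ordinarity in the sense of Bloch
and Kato.
\end{abstract}

\maketitle

\section{Introduction}
Let $Y$ be a smooth projective variety over a number field $K$. A
conjecture going back to Serre predicts that $Y$ has ordinary reduction
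at a set of primes of $K$ of positive density. When the canonical bundle
is trivial, such reductions are Frobenius split \cite[\S2]{JR}. The
conjecture was proved for elliptic curves by Serre, for abelian surfaces
by Ogus \cite{Og} (see \cite{Sa} for the exact density), and for $K3$
surfaces by Joshi and Rajan \cite[\S6]{JR} and by Bogomolov and Zarhin
\cite{BZ}. Further cases, with extra endomorphisms or small monodromy,
are treated in \cite{No,Pi,Fi,CLMPT,CL}.

These proofs compare the size of a Frobenius trace with its divisibility
by $p$. The comparison breaks down for an abelian threefold without
extra endomorphisms, where the relevant trace has size $p^{3/2}$. It
also breaks down for a general abelian or $K3$ surface at primes of
residue degree greater than one. Results on generic ordinarity, such as
\cite{Zh}, concern the generic fibre of a family and say nothing directly
about its fibres over number fields.

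In this paper we bound the number of varieties for which ordinary primes
can be scarce. Consider the principally polarized abelian threefolds of
stable Faltings height at most $h$ that can be defined over some number
field of degree at most $e$. Up to isomorphism over $\Qb$ there are
exponentially many in $h$. We show (Corollary~\ref{threefolds}) that all
but at most $h^{c(e)}$ of them have ordinary reduction at a set of primes
of positive upper density.

This follows from a statement valid in every dimension
(Theorem~\ref{abelian}). Restrict to abelian varieties whose Hodge group
is a full symplectic group over a totally real field. Then for every
large $x$, all but $(h/\epsilon)^c$ of them are ordinary at \emph{all}
places above $p$ for a proportion at least $1-\epsilon$ of the primes
$p\le x$. Theorem~\ref{hyper} is the same statement for smooth
hypersurfaces. For abelian surfaces and quartic $K3$ surfaces, these
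theorems cover the primes of higher degree which the trace argument
misses.

We fall short of the conjecture in two ways. We do not show that the set
of exceptions is empty, so we cannot name a new variety that satisfies
it. And since the exceptions may change with $x$, we obtain for an
individual variety an upper density only.

The proof uses an auxiliary polynomial. Transport the Hodge filtration
of a fibre by the Gauss--Manin connection. At a non-ordinary prime $p$,
the resulting formal leaf satisfies two kinds of algebraic equations up
to order $p$. One comes from the conjugate filtration, and the other from
the congruence $y^p\equiv y$ for rational numbers $y$. We construct a
polynomial of small height that vanishes on the solutions of these
equations for almost all $p\le x$ at once. The product formula makes it
vanish to high order along the leaf of every exceptional fibre, and
monodromy limits how often this can happen.

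The use of $y^p\equiv y$ together with a differential equation comes from
Stepanov's method, as applied by Heath-Brown \cite{HB} to a single prime.
The use of many primes in an auxiliary construction goes back to the
Chudnovskys \cite{CC}; see also Bost \cite{Bo}. Our zero estimate is a
form of Shidlovskii's lemma. The induction on subvarieties follows the
pattern of the determinant method as used in \cite{ELV}. A bound of the
same shape for specializations of endomorphism rings is due to Masser
\cite{Ma}.

In the last section we record consequences for Frobenius split and
Hodge--Witt reduction, and answer a question from \cite{JR}.

\section{Preliminaries}

\subsection{Ordinary varieties}\label{ordinary}
Let $Y$ be smooth and projective over a perfect field of characteristic
$p$. Assume that its crystalline cohomology is torsion free and that its
Hodge spectral sequence degenerates. Then $H^n_{dR}(Y)$ has a decreasing
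Hodge filtration $\Fil^\bullet$ and an increasing conjugate filtration
$\Con_\bullet$, where $\Con_i/\Con_{i-1}$ has dimension $h^{i,n-i}$. The
variety $Y$ is ordinary if and only if
\begin{equation}\label{opposite}
\Fil^j\cap\Con_{j-1}=0\quad\text{in }H^n_{dR}(Y)
\end{equation}
for all $n$ and $j$; see \cite[\S8]{BO}, \cite[1.3]{De} and
\cite[7.3]{BK}. For an abelian variety it is enough to take $n=j=1$.

For $Y$ over a number field, let $N(Y,x)$ be the number of rational
primes $p\le x$ such that $Y$ fails to have good ordinary reduction at
some place above $p$. Changing the model of $Y_{\Qb}$ changes $N(Y,x)$ by
a bounded amount. When we count isomorphism classes over $\Qb$, we fix
one model in each class.

\subsection{Families}\label{families}
Throughout Sections 2 and 3 we fix the following data.

Let $\cS\subset\A^N$ be a closed subscheme, smooth over $\Z[1/N_0]$, with
generic fibre $S$. We write $t=(t_1,\dots,t_N)$ for the coordinates, and
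assume that some of them form a system of \'etale coordinates on $\cS$.
Let $f:\mathcal X\to\cS$ be smooth and projective, with locally free Hodge
and de Rham cohomology and degenerate Hodge spectral sequence. Fix $n$ and
$j$. Put $H=H^n_{dR}(\mathcal X/\cS)$, and assume that $H$ and $\Fil^jH$
are free, the latter of rank $k\ge1$. Let
\[ V=\textstyle\bigwedge^kH, \]
with its Gauss--Manin connection, and let $\omega\in V$ generate
$\bigwedge^k\Fil^jH$. We fix a basis of $V$ and write $w$ for the
corresponding linear coordinates.

The base of any smooth projective family over a variety over $\Q$ has a
finite stratification whose strata have models of this kind.

We also fix an integer $e\ge1$. The letter $C$ denotes positive constants
that depend only on these data and may change from line to line.

For a place $v$ of a number field $E$, let $|\cdot|_v$ extend the usual
absolute value of $\Q$, and let $n_v=[E_v:\Q_v]/[E:\Q]$. For $s\in S(E)$
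put
\[ \|s\|_v=\max(1,|t_1(s)|_v,\dots,|t_N(s)|_v),\qquad
   h(s)=\sum_vn_v\log\|s\|_v. \]

\subsection{The Cartier operator}
Write $\cS_p$ for the reduction of $\cS$ modulo $p$.

\begin{lemma}\label{cartier}
There is an integer $\kappa$ such that for every large $p$ there is a
horizontal linear form $c_p:V\to\O$ on $\cS_p$ with the following
properties.
\begin{enumerate}
\item At every geometric point, $c_p$ vanishes on the line
$\bigwedge^kW$ of a $k$-plane $W\subset H$ if and only if
$W\cap\Con_{j-1}\ne0$.
\item The coefficients of $c_p$ are polynomials in $t$ of degree at most
$\kappa p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conjugate filtration is horizontal. The inverse Cartier operator
identifies $F^*{\rm gr}^i_{\Fil}H$, with its canonical connection, with
$\Con_i/\Con_{i-1}$ \cite[2.3]{Ka}. Let $c_p$ be the composite
\[ V\to\det(H/\Con_{j-1})\simeq F^*\det\Fil^jH=\O\cdot F^*\omega. \]
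It is horizontal and satisfies (1).

Let $\bar S$ be the normalization of the closure of $S$ in $\P^N$, and let
$\partial$ be one of its boundary divisors. By semistable reduction in
characteristic zero \cite{KKMS}, the family extends to a semistable one
over a finite cover of a neighbourhood of the generic point of
$\partial$. Spread this out. For large $p$, the logarithmic Hodge and de
Rham sheaves of the extended family are locally free, both spectral
sequences degenerate, and the Cartier isomorphism extends across the
boundary \cite[\S\S1--2]{Il}. So $c_p$ is regular when written in bases
of the extended bundles. The changes of basis come from characteristic
zero, and one of them enters through $F^*$. Hence the coefficients of
$c_p$ have poles of order at most $Cp$ along the reduction of $\partial$.

For large $p$ the reduction of $\bar S$ is normal, and its boundary
consists of the reductions of the divisors $\partial$. So the
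coefficients of $c_p$ extend to sections of $\O(m)$ with $m\le Cp$. After
spreading out, $\bigoplus_mH^0(\bar S,\O(m))$ is a finite module over the
homogeneous coordinate ring of $\P^N$, its formation commutes with
reduction modulo large $p$, and its generators restrict to polynomials on
$S$. This gives (2).
\end{proof}

We call a prime $p$ \emph{bad} for $s\in S(\Qb)$ if $s$ is integral at
some place above $p$ and $c_p(\omega)$ vanishes at its reduction there.
Equivalently, \eqref{opposite} fails for that reduction of the fibre.

\subsection{Horizontal sections}
Let $\sum_\alpha Y_\alpha(s)(t-t(s))^\alpha$ be the Taylor expansion, in
the \'etale coordinates, of the fundamental matrix of horizontal sections
of $V$ which is the identity at $s$. Put $\gamma_v=2N_0$ if $v$ is
archimedean or divides $N_0$, and $\gamma_v=1$ otherwise. Put
\[ \ell_m={\rm lcm}(1,\dots,m),\qquad
   \lambda_v(m)=\max(1,|\ell_m|_v^{-1}). \]
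Then $\sum_vn_v\log\lambda_v(m)=\log\ell_m\le2m$. The next lemma is the
usual $G$-function property, with its dependence on the point.

\begin{lemma}\label{taylor}
If $s$ has degree at most $e$ and $|\alpha|\le m$, then the entries of
$Y_\alpha(s)$ have $v$-adic absolute value at most
$\lambda_v(m)^C(\gamma_v\|s\|_v)^{C|\alpha|}$.
\end{lemma}

\begin{proof}
Differentiate the equations $\partial_iY=\Gamma_iY$ repeatedly. This shows
that the entries of $\alpha!\,Y_\alpha$ are polynomials in $t$ of degree
at most $C|\alpha|$, whose coefficients lie in $N_0^{-C|\alpha|}\Z$ and
have absolute values adding up to at most $(C|\alpha|)^{|\alpha|}$. This
settles the archimedean places. At a finite place we have
$|\alpha!|_v^{-1}\le2^{|\alpha|}$. So it also settles the places dividing
$N_0$, and those with $\|s\|_v>1$, since there $\|s\|_v\ge2^{1/e}$.

It remains to show that $\ell_m^CY_\alpha$ has entries in
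$\O(\cS)\otimes\Z_{(p)}$ for $p\nmid N_0$. This is clear for $p>m$. For
$p\le m$ it suffices, by smoothness, to check integrality at each point
$s\in\cS(W(\overline\F_p))$. Use the coordinates $z=t-t(s)$ and the
Frobenius lift $z\mapsto z^p$. The matrix $\Phi(z)$ of the crystalline
Frobenius on $V$ is integral, and so is $p^C\Phi(0)^{-1}$ \cite{BO}. Since
Frobenius is horizontal,
\[ Y(z)=\Phi(z)\,Y^\sigma(z^p)\,\Phi(0)^{-1}. \]
By induction on $r$, the coefficients of degree less than $p^r$ become
integral after multiplication by $p^{Cr}$. Take
$r=2\lfloor\log_pm\rfloor$.
\end{proof}

\subsection{Monodromy}\label{monodromy}
Let $Z\subset S$ be a closed subvariety, irreducible over $\Q$, with
smooth locus $Z^\circ$. Let $Z'$ be a connected component of
$Z^\circ(\C)$, and let $M$ be the identity component of the Zariski
closure of the monodromy of $R^nf_*\Q$ on $Z'$. We use two standard facts
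(\cite[\S5]{An}, \cite[III.A]{GGK}).
\begin{enumerate}
\item[(M1)] $M$ is a semisimple normal $\Q$-subgroup of the generic Hodge
group of $Z'$.
\item[(M2)] The period map of the universal cover of $Z'$ takes its
values in a single $M(\C)$-orbit.
\end{enumerate}

By (M2) the lines $[\omega(s)]$, read in a flat frame, lie in one orbit
$\G$ of $M(\C)$. By (M1) the Hodge cocharacter normalizes $M$, so the
stabilizer of a point of $\G$ is parabolic and $\G$ is a flag variety.
The Zariski closure of the set of these lines is stable under monodromy,
so it is all of $\G$.

Let $U_d\subset{\rm Sym}^dV|_{Z^\circ}$ be the smallest horizontal
subbundle containing $\omega^d$. It is defined over $\Q$. On $Z'$ its
fibre is spanned by the $v^d$ with $[v]\in\G$. Hence it is an irreducible
representation of $M_\C$, whose highest weight is $d$ times a fixed
weight. Let $q(d)$ be its rank. By Weyl's formula $q(d)$ is a product of
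at most $C$ factors $1+\mu d$ with $\mu\ge0$. Therefore
\begin{equation}\label{weyl}
q(d-1)\ge(1-C/d)\,q(d).
\end{equation}

The annihilators of the $U_d$ cut out, in the bundle of lines in
$V|_{Z^\circ}$, a fibration with fibre $\G$. Let $\G_Z$ be its closure in
$\P^N\times\P^{{\rm rk}V-1}$. Let $B=\bigoplus B_{m,d}$ be the quotient of
$\Z[t_0,t,w]$ by the ideal of all bihomogeneous polynomials that vanish on
$\G_Z$. It is torsion free and defines a model of $\G_Z$ over $\Z$.

\begin{definition}
We say that $Z$ is \emph{constant} if the Hodge filtration of $H$ is
horizontal on $Z^\circ$. We say that $Z$ is \emph{transversal} if, for
all large $p$, the form $c_p$ vanishes on no irreducible component of the
reduction of $\G_Z$.
\end{definition}

Points are constant. If $M=1$ on one component $Z'$, then $Z$ is constant,
by (M2) and Galois conjugation. For large $p$ the ring $B/pB$ is reduced
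and $t_0$ is not a zero divisor in it. So if $Z$ is transversal, then
$c_p$, homogenized to bidegree $(\kappa p,1)$, is not a zero divisor in
$B/pB$ for large $p$.

\section{Fibres with many non-ordinary primes}

\subsection{A covering theorem}
Degrees of subvarieties refer to their closures in $\P^N$ and count all
geometric components.

\begin{theorem}\label{main}
Let $h\ge2$ and $0<\epsilon\le1/2$. Let $\Sigma\subset S(\Qb)$ be a Galois
stable set of points of degree at most $e$ and height at most $h$. Assume
the following.
\begin{enumerate}
\item[(a)] The coordinates $t_i$ that take only rational values on
$\Sigma$ define a finite morphism from $S$ to an affine space.
\item[(b)] There are arbitrarily large $x$ for which every $s\in\Sigma$
has at least $\epsilon\pi(x)$ bad primes $p\le x$.
\item[(c)] Every closed $\Q$-irreducible subvariety that meets $\Sigma$ is
constant or transversal.
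\end{enumerate}
Then $\Sigma$ lies in a union of constant subvarieties of total degree at
most $(h/\epsilon)^C$.
\end{theorem}

The theorem follows from the next proposition.

\begin{proposition}\label{step}
Assume (a) and (b). Let $Z$ be transversal, of dimension $b\ge1$ and
degree $\Delta$, and put $\Lambda=\Delta h/\epsilon$. Then some polynomial
in $\Q[t]$ of degree at most $\Lambda^C$ vanishes on $\Sigma\cap Z$ but
not on $Z$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
Start with the irreducible components of $S$. Discard those that miss
$\Sigma$ and keep those that are constant. Replace each of the others by
the components of its intersection with the hypersurface of
Proposition~\ref{step}. Repeat. The process stops after at most $\dim S$
rounds, and B\'ezout's theorem gives the bound.
\end{proof}

We fix $Z$ as in the proposition for the rest of this section. We may
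assume that $\Sigma\cap Z$ and $Z$ lie on the same hypersurfaces of degree
at most $\Delta$, since otherwise there is nothing to prove. By (a) we can
choose coordinates $y=(y_1,\dots,y_b)$ among the $t_i$ that are
algebraically independent on $Z$ and rational on $\Sigma$.

Let $x$ be an integer as in (b). We take it as large as we please in terms
of $Z$, $\Sigma$, $h$ and $\epsilon$. Constants implied by $O(\cdot)$ may
depend on all of these, but not on $x$. The constants $C$ depend on none
of them.

\subsection{Local parameters}
\begin{lemma}\label{param}
Let $s\in\Sigma\cap Z^\circ$ and $E=\Q(s)$. The formal germ of $Z$ at $s$
has a parametrization $\xi(z)=s+\sum_{\alpha\ne0}\xi_\alpha z^\alpha$ over
$E$, with $z=(z_1,\dots,z_b)$, such that
\[ |\xi_\alpha|_v\le R_v^{|\alpha|},\qquad R_v\ge1,\qquad
   \sum_vn_v\log R_v\le\Lambda^C, \]
and $R_v=1$ for almost all $v$. Moreover, some polynomial in $\Q[t]$ of
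degree at most $N\Delta$ vanishes on $Z\setminus Z^\circ$ but not on $Z$.
\end{lemma}

\begin{proof}
Let $I$ be the space of polynomials of degree at most $\Delta$ that vanish
on $Z$. It is defined over $\Q$, and it is the common kernel of at most
$(\Delta+1)^N$ evaluations at points of $\Sigma$. By Cramer's rule it has
a basis of integer polynomials of logarithmic height at most $\Lambda^C$.

The differentials of elements of $I$ span the conormal space at every
smooth point of $Z$. Indeed, the equations of the images of $Z$ under
general linear projections to $\A^{b+1}$ already do so. A suitable
Jacobian minor of size $N-b$ therefore proves the last assertion.

Choose $N-b$ basis elements with independent differentials at $s$. Move
$s$ to the origin and multiply by the inverse of an invertible square
block of the Jacobian. The equations take the form $z'=\varphi(z',z)$,
where $(z',z)$ is a reordering of $t-t(s)$, and $\varphi$ has no constant
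term and no linear term in $z'$. Let $Q_v$ be the maximum of $1$ and the
absolute values of the coefficients of $\varphi$. Then
$\sum n_v\log Q_v\le\Lambda^C$.

Substitute $\tau z'$ for $z'$ and $\tau^2z$ for $z$, where
$|\tau|_v^{-1}=Q_v$ for finite $v$ and $|\tau|_v^{-1}=CQ_v$ for
archimedean $v$. In the first case the new equation has integral
coefficients, and so has its formal solution. In the second case it
defines a contraction of the unit polydisc. So we may take
$R_v=|\tau|_v^{-2}$.
\end{proof}

For such a point $s$, let $w_s(z)$ be the horizontal section of $\xi^*V$
with $w_s(0)=\omega(s)$. Its $d$-th power is a section of $U_d$, so
$(\xi(z),w_s(z))$ lies on $\G_Z$.

\subsection{The auxiliary polynomial}
Put
\[ L=C_1h/\epsilon,\qquad d=\lceil C_2\Delta L^b/\epsilon\rceil,\qquad
   D=\lfloor x/L\rfloor,\qquad T=\lfloor x/\Lambda^{C_3}\rfloor, \]
where $C_1,C_2,C_3$ are large constants, chosen in this order. Note that
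$d\le\Lambda^C$, and that $d$ does not depend on $x$.

Choose $q(d)$ monomials $w^\nu$ of degree $d$ that form a basis of
$U_d^\vee$ at the generic point of $Z$. Let $u=(u_1,\dots,u_b)$ be new
variables. We consider polynomials
\[ P(y,u,w)=\sum_{|\alpha|\le D}\ \sum_{|\beta|\le d}\ \sum_\nu
   P_{\alpha\beta\nu}\,y^\alpha u^\beta w^\nu,\qquad
   P_{\alpha\beta\nu}\in\Z, \]
and write $\|P\|=\sum|P_{\alpha\beta\nu}|$.

\begin{lemma}\label{siegel}
There is such a polynomial $P\ne0$, with $\log\|P\|\le\epsilon x/(10e)$,
which has the following property. For every prime $p$ with $T<p\le x$, the
polynomial $P(y,y^p,w)$, homogenized to bidegree $(2dx,d)$, is a multiple
of $c_p$ in $B/pB$.
\end{lemma}

\begin{proof}
The module $\bigoplus_mB_{m,d}\otimes\Q$ is finitely generated of rank
$q(d)$ over the homogeneous coordinate ring of the closure of $Z$. So
\[ {\rm rk}\,B_{m,d}=\Delta\,q(d)\,m^b/b!+O(m^{b-1}), \]
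and likewise for $d-1$. Put $m=2dx$, which is at least $D+dp$. As $x$ is
large, $c_p$ is not a zero divisor in $B/pB$ for $p>T$. So the condition
at $p$ consists of at most
\[ {\rm rk}\,B_{m,d}-{\rm rk}\,B_{m-\kappa p,d-1}
   \le C\Delta\,(dx)^b\,q(d)/d \]
linear congruences modulo $p$. Here we used \eqref{weyl} and
$\kappa p/m\le\kappa/(2d)$.

There are at least $D^bd^bq(d)/b!^2$ unknowns, and
$\sum_{p\le x}\log p\le2x$. By the pigeonhole principle there is a
non-zero solution with
\[ \log\|P\|\le C\Delta L^bx/d+O(\log x). \]
This is at most $\epsilon x/(10e)$ if $C_2$ is large enough.
\end{proof}

\begin{lemma}\label{vanish}
For every $s\in\Sigma\cap Z^\circ$, the series
\[ g_s(z)=P\bigl(y(\xi(z)),\,y(s),\,w_s(z)\bigr) \]
has no term of degree at most $T$.
\end{lemma}

\begin{proof}
Let $p$ be bad for $s$, with $T<p\le x$, and let $\mathfrak p$ be a place
of $E=\Q(s)$ above $p$ at which $c_p(\omega(s))$ vanishes. As $x$ is
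large, $\xi$ is $\mathfrak p$-integral. As $p>T$, so are the terms of
$w_s$ of degree at most $T$. We compute in the ring
$(\O_E/\mathfrak p)[z]/(z)^{T+1}$. Since $y(s)$ is rational and $p>T$, we
have
\[ y(\xi(z))^p=y(s)^p=y(s). \]
By Lemma~\ref{siegel}, $g_s$ is therefore a multiple of $c_p(w_s(z))$.
Both $c_p$ and $w_s$ are horizontal, so the derivatives of $c_p(w_s(z))$
vanish modulo $(z)^T$. Since $p>T$, this element equals its constant term
$c_p(\omega(s))$, which is zero. So every coefficient of $g_s$ of degree
at most $T$ is divisible by $\mathfrak p$.

Suppose that such a coefficient $a$ is not zero. By Lemmas~\ref{taylor}
and~\ref{param}, at a finite place $v$ we have
\[ |a|_v\le\lambda_v(T)^{Cd}\,(\gamma_v\|s\|_v)^{C(D+d+T)}\,R_v^T. \]
At an archimedean place the same bound holds with an extra factor $\|P\|$.
This follows from Cauchy's inequality on a polydisc of radius
$R_v^{-1}(\gamma_v\|s\|_v)^{-C}$. All these bounds are at least $1$. So
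the product formula gives
\[ \frac1e\sum_{\substack{T<p\le x\\ p\text{ bad for }s}}\log p
   \ \le\ \log\|P\|+ChD+(Cd+\Lambda^C)\,T+O(1). \]
Choose $C_1$ and then $C_3$ so that the second and third terms on the
right are each at most $\epsilon x/(10e)$, and so that
$T\le\epsilon x/10$. The right side is then at most
$3\epsilon x/(10e)+O(1)$. By (b) and the prime number theorem, the left
side is at least $\epsilon x/(2e)$. This is a contradiction.
\end{proof}

\subsection{A zero estimate}
We need the following theorem of Skoda and Waldschmidt \cite{Sk,Wa}.
Suppose that a non-zero polynomial of degree $\delta$ on $\C^b$ has
multiplicity at least $\mu$ at each point of a finite set. Then that set
lies on a hypersurface of degree at most $b\delta/\mu$.

\begin{lemma}\label{zero}
Let $Z'$ be a connected component of $Z^\circ(\C)$. Some polynomial in
$\C[t]$ of degree at most $\Lambda^C$ vanishes on $\Sigma\cap Z'$ and on
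no component of $Z_\C$.
\end{lemma}

\begin{proof}
View $P$ as a section on $Z'$ of $U_d^\vee\otimes\C[u]_{\le d}$, where the
second factor has the trivial connection. This section is not zero, by the
choice of $y$ and of the $w^\nu$. Let $\mathcal F$ be the horizontal
subbundle that it generates, and let $\rho$ be its rank. Then
$\rho\le(d+1)^C\le\Lambda^C$. Since $U_d^\vee$ has irreducible monodromy,
\[ \mathcal F=U_d^\vee\otimes\Xi \]
for a non-zero subspace $\Xi\subset\C[u]_{\le d}$. Fix $0\ne\psi\in\Xi$.
The polynomial $\psi(y)$ has degree at most $d$ and vanishes on no
component of $Z_\C$. So it remains to treat the set $\Sigma'$ of those
$s\in\Sigma\cap Z'$ with $\psi(y(s))\ne0$.

Fix finitely many derivations of $\O(Z)$ that span the generic tangent
space. Among the covariant derivatives of $P$ of order less than $\rho$
there is a generic basis $P_1,\dots,P_\rho$ of $\mathcal F$. Each $P_i$ is
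given by a polynomial of degree $D+O(1)$ in $t$. The dual of
$U_d^\vee\otimes\C[u]_{\le d}$ is generically spanned by finitely many
polynomial sections that do not depend on $x$. Pair the $P_i$ with a
suitable $\rho$ of them and take the determinant. This gives a polynomial
$\Theta(t)$, not identically zero on $Z'$, with
\[ \deg\Theta\le\rho D+O(1)\le\rho x. \]

Let $s\in\Sigma'$. The substitution $u=y(s)$, $w=w_s$ is a horizontal
linear form $\eta_s$ on $\mathcal F$ near $s$. It is not zero, because
$\psi(y(s))\ne0$. So it is part of a local horizontal frame of
$\mathcal F^\vee$. The $\eta_s(P_i)$ are derivatives of $\eta_s(P)=g_s$,
so by Lemma~\ref{vanish} they vanish to order at least $T-\rho$ at $s$.
Hence so does $P_1\wedge\dots\wedge P_\rho$, and so does $\Theta$.

Take a general linear projection $\A^N\to\A^b$. It is finite on the
projective closure of $Z$ and \'etale on $Z$ at the points of $\Sigma'$.
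The norm of $\Theta$ from the closure of $Z'$ is a non-zero polynomial on
$\C^b$ of degree at most $\Delta\rho x$. It has multiplicity at least
$T-\rho$ at each point of the image of $\Sigma'$. So this image lies on a
hypersurface of degree at most
\[ b\Delta\rho x/(T-\rho)\le\Lambda^C. \]
The pullback of this hypersurface contains no component of $Z_\C$.
Multiply its equation by $\psi(y)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{step}]
There are at most $\Delta$ components $Z'$. Multiply the polynomials given
by Lemma~\ref{zero} together with the one given by Lemma~\ref{param}. The
product has degree at most $\Lambda^C$, and it vanishes on $\Sigma\cap Z$
but not on $Z$. Since $\Sigma\cap Z$ is Galois stable, there is a
polynomial with rational coefficients and the same properties.
\end{proof}

\section{Primes of ordinary reduction}

\subsection{Abelian varieties}
Call a polarized abelian variety $A$ over $\Qb\subset\C$ \emph{of
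symplectic type} if ${\rm End}(A)\otimes\Q$ is a totally real field $F$
and the Hodge group of $A$ is the full centralizer of $F$ in $\Sp_{2g}$.
The case $F=\Q$ is that of a Hodge generic abelian variety.

Let $\mathcal A(g,e,h)$ be the set of $\Qb$-isomorphism classes of
principally polarized abelian varieties of dimension $g$ and stable
Faltings height at most $h$ which have a model over a number field of
degree at most $e$. This set is finite.

\begin{theorem}\label{abelian}
There is a constant $c=c(g,e)$ with the following property. Let $h\ge2$
and $0<\epsilon\le1/2$. Then for all sufficiently large $x$,
\[ \#\{A\in\mathcal A(g,e,h)\text{ of symplectic type}:
   N(A,x)>\epsilon\pi(x)\}\le(h/\epsilon)^c. \]
\end{theorem}

\begin{proof}
The set on the left is a subset of a fixed finite set. So it suffices to
bound a subset $\mathcal B$ that occurs for arbitrarily large $x$.

\emph{Reduction to Theorem~\ref{main}.}
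Each $A\in\mathcal B$ gives a point of bounded degree on the moduli space
with level $3$ structure, viewed as a variety over $\Q$. For a fixed
embedding by modular forms, its Weil height is at most a constant times
$h$ \cite[V.4]{FC}. Stratify the moduli space as in \S\ref{families}, with
$n=j=1$. We may assume that all our points lie in one stratum $S_1$ and
have the same degree $r$.

Put $S=S_1^r$, with the family pulled back from the first factor. For each
coordinate of $S_1$, adjoin the elementary symmetric functions of its $r$
copies as further coordinates of $S$. These new coordinates define a
finite morphism. Let $\Sigma$ consist of all orderings of the Galois
orbits of our points. It is Galois stable, its points have bounded degree
and height at most a constant times $h$, and it satisfies (a). It
satisfies (b) with $\epsilon/2$ in place of $\epsilon$.

On a geometric component of a constant subvariety, the first projection is
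constant. So Theorem~\ref{main} gives the bound once we have checked (c).

\emph{Verification of} (c).
Let $Z$ meet $\Sigma$. Some geometric component of $Z$ contains a point
whose fibre $A$ is of symplectic type. The generic Hodge group $G$ of that
component is a connected reductive subgroup of $\Sp_{2g}$ containing the
Hodge group of $A$. So $G_\C$ contains ${\rm SL}_2^g$, and its root system
contains all the long roots of $\Sp_{2g}$. It follows that
\[ G_\C=\prod_i\Sp(H_i) \]
for an orthogonal decomposition $H_\C=\bigoplus H_i$. The representation
$H^1(A,\Q)$ is irreducible, so the factors are Galois conjugate and $G$ is
$\Q$-simple. By (M1), either $M=1$, in which case $Z$ is constant, or
$M=G$.

Suppose that $M=G$. The $H_i$ are the eigenspaces of the endomorphisms of
the geometric generic fibre. Over a dense open subset of $Z$, the variety
$\G_Z$ then parametrizes the sums of Lagrangian subspaces of the $H_i$.
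This description is Galois invariant, so it holds over every geometric
component. The endomorphisms are defined over a finite \'etale cover of a
dense open subset, so the description persists modulo all large $p$. In
characteristic $p$ the subspace $\Con_0$ is Lagrangian and stable under
endomorphisms. It is therefore a sum of Lagrangian subspaces of the $H_i$,
and it has a complement of the same form. By Lemma~\ref{cartier}(1), $c_p$
vanishes identically on none of these fibres of $\G_Z$. The fibres are
geometrically irreducible, so $Z$ is transversal.
\end{proof}

\begin{corollary}\label{density}
There are a set $\mathcal B\subset\mathcal A(g,e,h)$ with at most
$(h/\epsilon)^c$ elements and a sequence $x_i\to\infty$ such that
$N(A,x_i)\le\epsilon\pi(x_i)$ for all $i$ and all
$A\in\mathcal A(g,e,h)\setminus\mathcal B$ of symplectic type. For a model
of such an $A$ over a number field $K$, the ordinary primes of $K$ have
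upper density at least $1-[K:\Q]\epsilon$.
\end{corollary}

\begin{proof}
Take for $\mathcal B$ a set that occurs in Theorem~\ref{abelian} for
arbitrarily large $x$. At most $[K:\Q]$ primes of $K$ lie over each $p$,
and the number of primes of $K$ of norm at most $x$ is asymptotic to
$\pi(x)$.
\end{proof}

\begin{corollary}\label{threefolds}
There is a constant $c=c(e)$ such that, for $h\ge2$, all but at most $h^c$
members of $\mathcal A(3,e,h)$ have ordinary reduction at a set of primes
of positive upper density, over any field of definition of degree at most
$e$.
\end{corollary}

\begin{proof}
If $A$ is not geometrically simple, its factors have dimension at most two
and Ogus's theorem \cite{Og} applies. Otherwise its endomorphism algebra
is $\Q$, a totally real cubic field, an imaginary quadratic field or a
sextic CM field. In the first two cases $A$ is of symplectic type
\cite[\S2]{MZ}, and we apply Corollary~\ref{density} with
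$\epsilon=1/(2e)$. In the third case Fit\'e \cite{Fi} proved that there is
a set of ordinary primes of positive density. In the fourth case $A$ is
ordinary above almost all primes that split completely in the CM field.
\end{proof}

\begin{example}
Fix a separable $\phi\in\Q[X]$ of degree $2g$, and let $J_a$ be the
Jacobian of $Y^2=(X-a)\phi(X)$. This family has Zariski dense monodromy in
$\Sp_{2g}$. By Hilbert irreducibility, $J_a$ has Hodge group $\Sp_{2g}$
for almost all integers $a$ in the sense of density. Its Faltings height
is $O(\log(2+|a|))$, and the map to moduli has finite fibres. So
$\mathcal A(g,1,h)$ has exponentially many members of symplectic type,
while Corollary~\ref{density} allows only polynomially many exceptions.
\end{example}

\subsection{Hypersurfaces}
Fix $n\ge2$ and $m\ge3$ with $(n,m)\ne(2,3)$. Call a smooth hypersurface
of degree $m$ in $\P^{n+1}_{\Qb}$ \emph{generic} if the Hodge group of its
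primitive cohomology is the full symplectic or special orthogonal group
$G$. Let $\mathcal H(e,h)$ be the set of $\Qb$-isomorphism classes of
generic hypersurfaces that have an equation of logarithmic height at most
$h$ over a number field of degree at most $e$.

\begin{theorem}\label{hyper}
There is a constant $c=c(n,m,e)$ such that, for $h\ge2$,
$0<\epsilon\le1/2$ and all sufficiently large $x$,
\[ \#\{Y\in\mathcal H(e,h):N(Y,x)>\epsilon\pi(x)\}\le(h/\epsilon)^c. \]
\end{theorem}

\begin{proof}
Only the middle cohomology can violate \eqref{opposite}. By Poincar\'e
duality it suffices to consider $j>n/2$. We treat each such $j$ with
$\Fil^j\ne0$ separately, with $\epsilon/(2n)$ in place of $\epsilon$.
Construct $S$ and $\Sigma$ from the space of smooth equations, as in the
proof of Theorem~\ref{abelian}. By Griffiths's infinitesimal Torelli
theorem \cite{Gr}, the fibres over a geometric component of a constant
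subvariety are all isomorphic. So again it remains to check (c).

Let $Z$ meet $\Sigma$. Some geometric component of $Z$ has generic Hodge
group $G$. The primitive cohomology has rank at least $10$, so $G$ is
simple. By (M1), either $Z$ is constant or $M=G$. In the second case
$\G_Z$ is, over $Z^\circ$, the variety of isotropic $k$-planes in the
primitive cohomology. Its fibres are geometrically irreducible, because
for even $n$ the primitive middle Hodge number is not zero.

In large characteristic, $\Con_{j-1}$ is the orthogonal of $\Con_{n-j}$.
The latter has dimension $k$, and it is isotropic and primitive because
$n-j<n/2$. Some primitive isotropic $k$-plane pairs perfectly with it, and
this plane meets $\Con_{j-1}$ in zero. So $Z$ is transversal.
\end{proof}

The analogue of Corollary~\ref{density} follows in the same way.

\section{Primes of Frobenius split and Hodge--Witt reduction}

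\subsection{Consequences}
Ordinary varieties are Hodge--Witt \cite{IR}, and they are Frobenius split
when the canonical bundle is trivial \cite[\S2]{JR}. So all the results of
Section 4 hold for Hodge--Witt reduction, and they bound the exceptions to
the upper density form of the conjecture in \cite[\S7]{JR}. They also hold
for Frobenius split reduction, in the case of abelian varieties and of
Calabi--Yau hypersurfaces of any dimension at least two.

\subsection{Hodge level one}
Joshi and Rajan \cite[\S7]{JR} ask whether a Fano variety of Hodge level at
most one has Hodge--Witt reduction at almost all primes. This needs none
of the above. It follows quickly from a formula of Ekedahl, without the
Fano hypothesis.

\begin{proposition}
Let $Y$ be smooth and projective over a number field, with $h^{i,j}(Y)=0$
for $|i-j|\ge2$. Then $Y$ has Hodge--Witt reduction at all but finitely
many primes.
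\end{proposition}

\begin{proof}
Almost every reduction satisfies the assumptions of \S\ref{ordinary} and
has the same Hodge numbers as $Y$. For such a variety, Ekedahl
\cite[IV.3]{Ek} proved that
\[ h^{i,j}=m^{i,j}+T^{i,j}-2T^{i-1,j+1}+T^{i-2,j+2}. \]
Here the $T^{i,j}$ are the domino numbers, and
$m^{i,j}=\sum_\lambda\max(0,1-|\lambda-i|)$, where $\lambda$ runs over the
slopes of $H^{i+j}_{\rm cris}$. By Mazur's theorem the slopes in degree
$n$ lie between $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$, and they have
the same number and the same sum as the Hodge slopes. Hence
$m^{i,j}=h^{i,j}$. By induction on $i$ all the $T^{i,j}$ vanish, which
means that the reduction is Hodge--Witt \cite{IR}.
\end{proof}

\subsection{A question}
In Lemma~\ref{vanish} the order of vanishing falls as the height of the
point grows. For this reason the method cannot exclude a very sparse
infinite sequence of exceptions.

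\begin{question}
Fix $g$, $e$ and $\epsilon$. Is the number of exceptions in
Theorem~\ref{abelian} bounded independently of $h$?
\end{question}

Serre's conjecture in its strong form predicts that, at primes of degree
one, there are no Hodge generic exceptions at all.

\end{document}
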